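\documentclass[a4paper,11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Hybrid Rounding and a Single-Exponential Scheme\\ for the Multiple Knapsack Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiple knapsack problem with any number of knapsacks of
arbitrary capacities. We combine geometric and arithmetic rounding with a
dynamic program that records only a few constraints exactly. This gives a
deterministic $(1-\varepsilon)$-approximation algorithm that runs in time
$2^{O(1/\varepsilon)}+|I|^{O(1)}$ on an input $I$. The best published bound, due
to Jansen, has exponent $O(\varepsilon^{-1}\log^4(1/\varepsilon))$. The new exponent is
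optimal up to a constant factor, unless Subset Sum can be solved in
subexponential time. As an application, $n$ items that fit into $k$ bins can be
packed into $k+1$ bins with $2^{O(k)}+O(n)$ operations, which improves the bound
$2^{O(k\log^2k)}+O(n)$.
\end{abstract}

\section{Introduction}

An instance $I$ of the \textit{Multiple Knapsack Problem} (MKP) consists of $n$
items and $m$ knapsacks. Item $i$ has a profit $p_i$ and a weight $w_i$, and
knapsack $b$ has a capacity $c_b$. All these numbers are positive rationals. We
want to place items of the greatest total profit in the knapsacks without
overloading any of them. As an integer program, the problem reads
\begin{align*}
\text{maximize}\quad &\sum_{i,b}p_ix_{ib}\\
\text{subject to}\quad &\sum_i w_ix_{ib}\le c_b, && b=1,\dots,m,\\
&\sum_b x_{ib}\le 1, && i=1,\dots,n,\\
&x_{ib}\in\{0,1\}.
\end{align*}
Only the $n$ largest knapsacks are useful, so we assume $m\le n$. We also assume
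that every item fits into some knapsack.

We write $OPT$ for the optimal value, $p(S)$ for the profit of a solution $S$,
and $|I|$ for the length of the input. Then $p_{\max}\le OPT\le np_{\max}$. An
\textit{approximation scheme} receives $I$ and $\varepsilon\in(0,1)$ and returns a
feasible solution of profit at least $(1-\varepsilon)OPT$. Logarithms are binary.

\paragraph{Known Results}

For a single knapsack there are schemes polynomial in $1/\varepsilon$. For two
knapsacks there is none unless P${}={}$NP \cite{CKP,CK}. The work on MKP falls
into three groups.

\begin{enumerate}
\item \textit{Polynomial time approximation schemes.} Kellerer \cite{Kel} gave
one for equal capacities. Chekuri and Khanna \cite{CK} handled arbitrary
capacities in time $n^{O(\varepsilon^{-8}\log(1/\varepsilon))}$.

\item \textit{Efficient polynomial time approximation schemes} (EPTAS), where the
degree of the polynomial does not depend on $\varepsilon$. Jansen \cite{J09} obtained
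the first one, with time $2^{O(\varepsilon^{-5}\log(1/\varepsilon))}|I|^{O(1)}$. He then
improved this to $2^{O(\varepsilon^{-1}\log^4(1/\varepsilon))}+|I|^{O(1)}$ \cite{J12}, which
is still reported as the best bound in \cite{Chen}. He also showed that a modified
round-up property for bin packing would reduce $\log^4$ to $\log^2$. A
counterexample to that property has since been announced \cite{OAbin}.

\item \textit{Lower bounds.} Jansen, Land and Land \cite{JLL} excluded time
$2^{o(1/\varepsilon)}|I|^{O(1)}$ under the Exponential Time Hypothesis. A refutation of
this hypothesis has been announced \cite{OAeth}, so we appeal only to the following
standard reduction. Given a Partition instance with $n$ numbers, take two
knapsacks of half the total weight, unit profits, and $\varepsilon=1/(n+1)$. Any scheme
then decides the instance. Hence time $2^{o(1/\varepsilon)}|I|^{O(1)}$ for MKP would give
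time $2^{o(n)}|I|^{O(1)}$ for Partition and Subset Sum. No such algorithm is known;
see \cite{OAss} for a recent bound of $O(2^{0.49n})$.
\end{enumerate}
These results leave open whether the exponent can be linear in $1/\varepsilon$.

\paragraph{New Results}

We answer this question with a deterministic scheme that runs in time
$2^{O(1/\varepsilon)}+|I|^{O(1)}$ (Theorem~\ref{thm:main}). It follows that bin packing
with $k$ bins can be solved up to one extra bin with $2^{O(k)}+O(n)$ operations
(Corollary~\ref{cor:bin}). Jansen, Kratsch, Marx and Schlotter \cite{JKMS} needed
$2^{O(k\log^2k)}+O(n)$. The constants in our exponents are very large, and we have
not tried to reduce them.

Our starting point is the idea of Mastrolilli and Hutter \cite{MH} for a single
knapsack with a cardinality bound. They observed that arithmetic and geometric
rounding each waste a logarithmic factor, and that a combination of the two avoids
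it. With many knapsacks the weights must be rounded too. Grouping them separately
in every range of profits leaves far more than $1/\varepsilon$ item types. We deal with
these types in two ways.

When a knapsack holds many items of one type, we treat them as a \emph{bundle}.
Bundles are described on a hybrid grid. Its intervals change length geometrically,
and each is cut arithmetically both by rank and by weight. A count and a sum for
each cell are enough to repack the bundles (Section~\ref{sec:bundles}).

The remaining items are spread over many knapsacks, so their counts fluctuate
little. For them we give a dynamic program that leaves most constraints out of its
states and controls them by a quadratic potential. A constraint enters the state
only when it is about to be violated (Section~\ref{sec:dp}).

Several ingredients are known. Guessing how many items of each rounded profit are
used goes back to \cite{CK}, and linear grouping to \cite{FL}. Grouping knapsacks by
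rank appears in \cite{J09,FKNRS}. Gluing items and measuring errors by prefix counts
are used for bin packing in \cite{HR}. Dynamic programs over a well-ordered sequence
of columns are due to Eisenbrand and Weismantel \cite{EW}. Dynamic programs with
constraints outside the state occur, in other forms, in \cite{BLR,J26}. Our potential
argument borrows from random-order online optimization \cite{AD}, and the freezing of
a coordinate at its boundary borrows from constructive discrepancy theory \cite{LM}.
The proofs below are self-contained.

\section{Rounding techniques for MKP}\label{sec:round}

We fix the constant $K=128$. Let $d$ be a power of two with $d\ge 2^{K+3}$ and
$d\ge\log n$. Its value, of order $1/\varepsilon+\log n$, is chosen in
Section~\ref{sec:analysis}. Anything polynomial in $n$ and $d$ is $2^{O(d)}$, and all
hidden constants are absolute. To \emph{guess} a quantity means to try all its
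possible values.

We first guess $P\in\{2^ip_{\max}:0\le i\le\lceil\log n\rceil\}$ with
$P/2\le OPT\le P$, and we multiply all profits by $d/P$. From now on
\[
d/2\le OPT\le d .
\]
Our goal is to lose only $O(1)$ profit while spending $2^{O(d)}$ time. With each
index $j\ge1$ we associate four powers of two,
\begin{equation}\label{eq:par}
q=2^j,\qquad t=q^{K-1},\qquad \mu=q^{K-10},\qquad h=q^3 .
\end{equation}
The index will always be clear from the context. We often use that
$\sum_{j\ge1}j^2/q=O(1)$.

\subsection{Rounding the profits}

We delete the items of profit less than $2^{-d}$, which loses at most
$n2^{-d}\le1$. We round each profit in $[2^e,2^{e+1})$ down to a multiple of $2^e/d$,
which loses at most $OPT/d\le1$. All profits are now multiples of $2^{-d}/d$. Items of
equal profit form a \emph{class}. There are at most $d$ classes for each $e$, and at
most $2d^2$ in total.

Let $J$ be the least integer with $2^{KJ}\ge d^{14}$, so that
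\begin{equation}\label{eq:J}
2^J<2d^{14/K}.
\end{equation}
An item of profit $p$ is \emph{large} if $p\ge1$. It is \emph{medium of level
$j$}, for $1\le j\le J$, if $q^{-K}\le p<2^Kq^{-K}$. All other items are
\emph{small}, and their profits are less than $d^{-14}$. Deleting $O(t)$ items from each
level $j$ loses $\sum_jO(1/q)=O(1)$ profit.

Sort each class by non-decreasing weight, and fix an optimal solution of the
rounded instance that takes an initial segment of each class. Let it take $n_c$
items from class $c$, whose profit we call $p_c$. For the large and the medium classes
define
\[
(g_c,\omega_c)=
\begin{cases}
(n_c,\;p_c)&\text{if $c$ is large,}\\
(\lfloor n_c/q^{K+1}\rfloor,\;q)&\text{if $c$ is of level $j$.}
\end{cases}
\]
Then $\sum_cg_c\omega_c\le\sum_cn_cp_c\le d$. Since $\omega_c\ge1$, the number of
non-negative integer vectors $g$ with $\sum_cg_c\omega_c\le d$ is at most
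\[
\exp(d)\prod_c\frac1{1-\exp(-\omega_c)}
\le\exp\Big(d+2\sum_c\exp(-\omega_c)\Big)=2^{O(d)} .
\]
The last step holds because
$\sum_c\exp(-\omega_c)\le d\sum_{e\ge0}\exp(-2^e)+Kd\sum_{j\ge1}\exp(-2^j)$. This count is an
upper-bound counterpart of the estimate for geometric sums in \cite{MH}.

We guess $g$. We keep the first $g_c$ items of each large class, the first
$(g_c+1)q^{K+1}$ items of each class of level $j$, and the first $\lfloor d/p_c\rfloor$
items of each small class. A shorter class is kept whole. The fixed solution survives.
There remain at most $d$ large items, and the small items have total profit at most
$2d^3$. Level $j$ has at most $Kd$ classes, so it keeps at most
$dq^K+Kdq^{K+1}\le(K+1)dq^{K+1}$ items. By (\ref{eq:J}), the number $M$ of medium
items is $d^{O(1)}$.

\subsection{Rounding the weights}

We first bound the range of the medium weights. If the solution has no medium item,
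which we guess, we delete all medium items. Otherwise we guess its heaviest medium
item, of weight $w^*$, and the knapsack that holds it. We remove that item from the
solution, at a loss of less than $1$. The freed space holds all medium items of weight at
most $w^*/M$. We pack them there once and for all, and reduce the capacity by $w^*$.
We also delete the medium items heavier than $w^*$. The remaining medium weights are
within a factor $M$ of each other.

Next we apply linear grouping. We sort level $j$ by non-decreasing weight and cut
it into \emph{types} of $t$ consecutive items; the last type may be shorter. Every weight
is raised to the largest weight in its type. To keep the solution feasible, list its
items of level $j$ in the same order, delete the last $t$, and move the $i$-th item to
the position of the $(i+t)$-th. The latter belongs to a later type, so its original
weight is at least the raised weight of the former. The total loss is $O(1)$.

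We treat each small class $c$ in the same way, with types of $\lceil d^{-2}/p_c\rceil$
items. This creates at most $d^3$ types per class and loses at most $2d^{-2}$ per
class. We have shown the following.

\begin{lemma}\label{lem:reduce}
Each of $2^{O(d)}$ guesses yields a set of items already packed and a reduced
instance with these properties.
\begin{enumerate}
\item[(i)] There are at most $d$ large items.
\item[(ii)] Level $j$ has at most $(K+1)dq^2$ types, each with at most $t$ items of a
common weight. The medium weights are within a factor $M=d^{O(1)}$ of each other.
\item[(iii)] There are at most $2d^5$ small types, each made of identical items. The
small items have total profit at most $2d^3$.
\end{enumerate}
Every solution of the reduced instance, together with the packed items, is feasible
for $I$. For the correct guess the reduced instance has a solution $S$ with $p(S)\le d$
such that $S$ and the packed items have total profit at least $OPT-O(1)$.
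\end{lemma}

\subsection{Hybrid rounding for bundles}\label{sec:bundles}

Fix a non-empty level $j$. Let its types have weights $a_1\le\dots\le a_D$, where
$D=O(dq^2)$ and $a_D\le Ma_1$. A \emph{bundle} of type $\tau$ is a container of capacity
$\mu a_\tau$. We think of it as $\mu$ \emph{places} of weight $a_\tau$, but it may be filled
with any items that respect its capacity. We cannot afford to record the number of
bundles of every type, so we look for a coarser description.

We assign the types, in order, to intervals $[x_k,x_{k+1}]$ of lengths
$\lambda_k=x_{k+1}-x_k$, for $k\ge1$. Start with $x_0=0$ and $x_1=\lambda_0=a_1$. While some type
is unassigned, let $x_k+\delta$ be the weight of the $h^2$-th unassigned type. Put
$\delta=\infty$ if fewer than $h^2$ types remain. There are three cases.
\begin{enumerate}
\item[(a)] If $\delta\ge2\lambda_{k-1}$, set $\lambda_k=2\lambda_{k-1}$ and assign the remaining types of
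weight less than $x_{k+1}$.
\item[(b)] If $\lambda_{k-1}/h\le\delta<2\lambda_{k-1}$, set $\lambda_k=\delta$ and assign the next $h^2$ types.
\item[(c)] If $\delta<\lambda_{k-1}/h$, set $\lambda_k=\lambda_{k-1}/h$ and assign the remaining types
of weight at most $x_{k+1}$.
\end{enumerate}
An interval is \emph{sparse} in cases (a) and (b), where it receives at most $h^2$
types. It is \emph{dense} in case (c).

Cases (b) and (c) assign at least $h^2$ types each, so they occur at most $D/h^2$
times. They decrease the length by a factor of at most $h$, whereas case (a) doubles it.
Moreover $\lambda_k\le2\lambda_{k-1}\le2x_k\le2a_D\le 2M\lambda_0$. Hence case (a) occurs at most
$1+\log M+(D/h^2)\log h$ times.

For a type $\tau$ of interval $k$ define its \emph{index}
\[
\hat a_\tau=\lfloor h^2(a_\tau-x_k)/\lambda_k\rfloor\in\{0,\dots,h^2\}.
\]
Items, bundles and places have the index of their type. Within each interval we cut
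the sequence of types after every $h$ types, and also wherever
$\lfloor\hat a_\tau/h\rfloor$ changes. We call the resulting parts \emph{pieces}. A piece
contains at most $ht$ items, and its indices differ by less than $h$. An interval with
$D'$ types has at most $D'/h+h+1$ pieces. The number of pieces of level $j$ is therefore
\begin{equation}\label{eq:pieces}
O\big((D/h)\log h+h\log M\big)=O(dj/q+q^3\log d).
\end{equation}
Two numbers per piece carry all the information that we need.

\begin{lemma}\label{lem:bundle}
Let a set of items and a multiset of bundles of level $j$ be given. Suppose that in
every piece the number of items equals the number of places, and the sum of the indices
of the items equals that of the places. Then all but $12t$ of the items can be packed
into the bundles, with $d^{O(1)}$ operations.
\end{lemma}

\begin{proof}
We first treat each interval $k$ separately. We \emph{evict} at most $6t$ of its
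items and replace each by a \emph{vacancy}, which is a dummy item of weight
$x_{k-1}$. We then pack the other items and the vacancies into the bundles of the
interval. Let the interval have $\nu$ items, and hence $\nu$ places. Sort both by type,
keeping the places of each bundle together. The $r$-th item and the $r$-th place then
lie in the same piece.

\emph{Dense intervals.} Let $e=\min\{\nu,ht\}$, a multiple of $\mu$. For $r\le\nu-e$ put
item $r$ in place $r+e$. This place lies in a later piece, so the item fits.
Distribute the last $e$ items over the first $e/\mu$ bundles, $\mu$ to each, and evict
$\mu/h$ items from each of these bundles. This evicts $e/h\le t$ items. Since
$x_{k-1}=x_k-h\lambda_k$, such a bundle has load at most
\[
(\mu-\mu/h)(x_k+\lambda_k)+(\mu/h)(x_k-h\lambda_k)\le\mu x_k,
\]
which is within its capacity.

\emph{Sparse intervals.} Here $\nu\le h^2t$, so the number of bundles is
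$f=\nu/\mu\le q^{15}$. Let $\alpha_r$ and $\beta_r$ be the indices of the $r$-th item and the
$r$-th place. A complete piece contributes zero to $\sum_{r\le i}(\alpha_r-\beta_r)$. An
incomplete piece contributes at most $ht$ terms, each less than $h$. Thus
\begin{equation}\label{eq:major}
\sum_{r\le i}(\alpha_r-\beta_r)\le h^2t\qquad\text{for all }i\le\nu .
\end{equation}
Evict the first $e=\min\{\nu,6t\}$ items. We now have $\nu$ objects, to which we give
integer \emph{sizes}: $s_r=-h^2/2$ for the vacancies ($r\le e$), and $s_r=\alpha_r+1$ for
$r>e$. Because $x_{k-1}\le x_k-\lambda_k/2$, an object of size $s$ weighs at most
$x_k+s\lambda_k/h^2$. So a bundle of type $\tau$ can hold any $\mu$ objects of total size at
most $\mu\hat a_\tau$. The sizes are non-decreasing, and any two differ by at most $2h^2$.

We claim that
\begin{equation}\label{eq:slack}
\sum_{r\le i}(\beta_r-s_r)\ge\mu h^2/2\qquad\text{for }\mu\le i\le\nu .
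\end{equation}
If $i\le e$, every term is at least $h^2/2$. If $i>e$, then $e=6t$, and by
(\ref{eq:major}) the sum is at least $-h^2t+3h^2t-\nu\ge h^2t$. This proves the claim.

Start from any assignment of $\mu$ objects to each bundle. The \emph{excess} of a
bundle of type $\tau$ is its total size minus $\mu\hat a_\tau$. Swap two objects whenever this
decreases the sum of the squared excesses. That sum is an integer of magnitude
$d^{O(1)}$, so we stop after $d^{O(1)}$ swaps.

Let $e_1\ge\dots\ge e_f$ be the final excesses, and suppose that $e_1>0$. Let $\ell$ be
the first index with $e_\ell-e_{\ell+1}>2h^2$, or $\ell=f$ if there is none. Moving an amount
$\eta$ of size from bundle $b$ to bundle $b'$ changes the sum of squares by
$2\eta(\eta-e_b+e_{b'})$. This is negative for $0<\eta\le 2h^2$ and $b\le\ell<b'$. Hence the
first $\ell$ bundles hold $\ell\mu$ smallest objects, and (\ref{eq:slack}) gives
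$e_1+\dots+e_\ell\le-\mu h^2/2$. On the other hand $e_b>-2h^2(b-1)$ for $b\le\ell$, so
$e_1+\dots+e_\ell>-h^2f^2$. This is a contradiction, since $\mu\ge2q^{30}\ge2f^2$. Thus no
bundle is overloaded.

\emph{Placing the evicted items.} List the evicted items in order of their
intervals, and do the same with the vacancies. Each interval contributes the same
number to both lists, at most $6t$. If the $i$-th evicted item comes from interval $k$,
it weighs at most $x_{k+1}$. The $(i+12t)$-th vacancy, if it exists, comes from an
interval $k'\ge k+2$ and weighs $x_{k'-1}\ge x_{k+1}$. We put the item there. At most
$12t$ items remain.
\end{proof}

\section{Dynamic programming with flexible constraints}\label{sec:dp}

This section does not refer to knapsacks. Let $\mathcal Y$ be a finite set of integer
vectors, called \emph{columns}. Their coordinates are divided into a set $\mathcal E$ of
\emph{exact} and a set $\mathcal F$ of \emph{flexible} coordinates. We are given positive
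integers $T\ge2$ and $V$, and a positive integer $U_r$ for each coordinate $r$. Each
$r\in\mathcal F$ also has an integer \emph{target} $\gamma_r$, a positive integer
\emph{tolerance} $\theta_r$ and a positive integer \emph{price} $\kappa_r$. For $r\in\mathcal E$ we
put $\theta_r=0$. We write
\[
\langle u,v\rangle=\sum_{r\in\mathcal F}\frac{\kappa_r}{\theta_r^2}u_rv_r,\qquad
\|u\|^2=\langle u,u\rangle,\qquad \kappa(F)=\sum_{r\in F}\kappa_r .
\]
A sequence $y^1,\dots,y^T$ of columns, with repetitions allowed, is \emph{regular} if
\begin{equation}\label{eq:regular}
\sum_iy^i_r=\gamma_r\ \ (r\in\mathcal F),\qquad
\sum_i|y^i_r|\le U_r\ \ (r\in\mathcal E\cup\mathcal F),\qquad
\sum_i\|y^i\|^2\le V .
\end{equation}
Knowing only that a regular sequence exists, we want to find a sequence with nearly
the same sum.

\subsection{The table}

A \emph{signature} is a pair $(F,z)$. Here $F\subseteq\mathcal F$ is a set of \emph{frozen}
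coordinates, and $z$ is an integer vector on $\mathcal E\cup F$ with
$|z_r|\le U_r+2\theta_r$. Consider a sequence of $s$ columns with sum $u$. Its
\emph{deviation} in a coordinate $r\in\mathcal F$ is $u_r-s\gamma_r/T$. The sequence
\emph{conforms} to $(F,z)$ if $u$ equals $z$ on $\mathcal E\cup F$ and every
$r\in\mathcal F\setminus F$ has deviation at most $\theta_r$ in absolute value. Its
\emph{potential} for this signature is
\[
\sum_{r\in\mathcal F\setminus F}\frac{\kappa_r}{\theta_r^2}\Big(u_r-\frac{s\gamma_r}T\Big)^2 .
\]

For each stage $s=0,\dots,T$ and each signature, the table stores at most one sequence
of $s$ columns. At stage $0$ it stores only the empty sequence, under $(\varnothing,0)$.
To fill the entry $(F',z')$ at stage $s+1$, consider all entries of stage $s$ whose frozen
set is contained in $F'$, and all ways of appending one column to them. Among the results
that conform to $(F',z')$, store one of least potential, breaking ties by a fixed rule.
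Finding the best column for one given entry and one given $(F',z')$ is the
\emph{extension problem}.

Frozen sets only grow. So the entries with $\kappa(F)\le19V$ can be computed without the
others, and the algorithm computes only these. For them $1\le2^{19V-\kappa(F)}$, and
therefore the number of their signatures is at most
\begin{equation}\label{eq:Z}
Z=2^{19V}\prod_{r\in\mathcal E}(2U_r+1)
\prod_{r\in\mathcal F}\big(1+(2U_r+4\theta_r+1)2^{-\kappa_r}\big).
\end{equation}
The algorithm solves at most $TZ^2$ extension problems.

\subsection{Few coordinates need to be frozen}

The table is deterministic. Randomness enters only in the next proof.

\begin{lemma}\label{lem:dp}
Let $y^1,\dots,y^T$ be regular. At stage $T$ the table has an entry with
$\kappa(F)\le19V$ whose sum $u$ satisfies $u_r=\sum_iy^i_r$ for $r\in\mathcal E$, and
$|u_r-\gamma_r|\le2\theta_r$ for $r\in\mathcal F$.
\end{lemma}

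\begin{proof}
We work with the full table, without the bound on $\kappa(F)$. Put the columns
$y^1,\dots,y^T$ in a uniformly random order, and let $v^s$ be the sum of the first $s$.
We define signatures $(F_s,z^s)$, whose entries at stage $s$ exist and have sums $u^s$,
such that
\begin{equation}\label{eq:inv}
|u^s_r-v^s_r|\le2\theta_r\ \text{ for all }r,\qquad
|v^s_r-s\gamma_r/T|\le\theta_r\ \text{ for }r\in\mathcal F\setminus F_s .
\end{equation}
We start with $(\varnothing,0)$. Given $(F_s,z^s)$, let $y$ be the next column, and put
$\tilde u=u^s+y$. Let $A_{s+1}$ be the set of $r\in\mathcal F\setminus F_s$ with
$|\tilde u_r-(s+1)\gamma_r/T|>\theta_r$. Define $B_{s+1}$ in the same way with $v^{s+1}$ in place
of $\tilde u$. Let $F_{s+1}=F_s\cup A_{s+1}\cup B_{s+1}$, and let $z^{s+1}$ be the restriction of
$\tilde u$ to $\mathcal E\cup F_{s+1}$.

Since $\tilde u-v^{s+1}=u^s-v^s$, we have $|\tilde u_r|\le U_r+2\theta_r$. So
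$(F_{s+1},z^{s+1})$ is a signature. The extended sequence conforms to it, so its entry
exists. On $\mathcal E\cup F_{s+1}$ the stored sum $u^{s+1}$ equals $\tilde u$. On the other
coordinates both $u^{s+1}$ and $v^{s+1}$ deviate by at most $\theta_r$. Hence (\ref{eq:inv})
is preserved. At stage $T$ it gives the asserted properties of the sum. It remains to
show that $\mathbb E\,\kappa(F_T)\le19V$, for then some order has $\kappa(F_T)\le19V$.

On $\mathcal F$ write $\bar y^i=y^i-\gamma/T$ and $\bar v^s=v^s-s\gamma/T$. Then
$\sum_i\bar y^i=0$, and $\sum_i(\bar y^i_r)^2\le\sum_i(y^i_r)^2$ for each $r$. Given the first
$s<T$ columns, the next centred column $\bar y$ has conditional mean $-\bar v^s/(T-s)$.
Unconditionally it is uniform among the $\bar y^i$, so $\mathbb E\|\bar y\|^2\le V/T$. Expanding
the square also gives, for $s<T$,
\begin{equation}\label{eq:var}
\mathbb E\|\bar v^s\|^2=\frac{s(T-s)}{T(T-1)}\sum_i\|\bar y^i\|^2\le\frac{T-s}{T}\,V .
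\end{equation}

\emph{The sets $B_s$.} Fix $r\in\mathcal F$. Given the first $s$ columns, the term
$2\bar v^s_r\bar y_r$ has non-positive mean. So the conditional mean of
$(\bar v^{s+1}_r)^2-(\bar v^s_r)^2$ is at most that of $\bar y_r^2$. Let $\sigma$ be the first
stage with $|\bar v^\sigma_r|>\theta_r$, or $\sigma=T$ if there is none. Summing the increments up
to stage $\sigma$ gives $\mathbb E(\bar v^\sigma_r)^2\le\sum_i(y^i_r)^2$. By Markov's inequality, $r$
belongs to some $B_s$ with probability at most $\theta_r^{-2}\sum_i(y^i_r)^2$. Hence
$\mathbb E\,\kappa(\bigcup_sB_s)\le V$.

\emph{The sets $A_s$.} Let $\xi^s$ be the vector of deviations of $u^s$, with the
coordinates in $F_s$ set to zero. Then $\|\xi^s\|^2$ is the potential of the stored entry.
Define
\[
\Psi_s=\|\xi^s\|^2+\kappa(A_1\cup\dots\cup A_s).
\]
Each $r\in A_{s+1}$ contributes more than $\kappa_r$ to $\|\xi^s+\bar y\|^2$, and nothing to the
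potential for the new signature. The stored entry has no larger potential than the
extension by $y$. Therefore $\|\xi^{s+1}\|^2+\kappa(A_{s+1})\le\|\xi^s+\bar y\|^2$, that is,
\[
\Psi_{s+1}\le\Psi_s+2\langle\xi^s,\bar y\rangle+\|\bar y\|^2 .
\]
Let $Q=\max_s\mathbb E\Psi_s$. The table does not depend on the order, so $\xi^s$ is determined
by the first $s$ columns. By the Cauchy--Schwarz inequality and (\ref{eq:var}),
\[
\mathbb E\langle\xi^s,\bar y\rangle=-\frac{\mathbb E\langle\xi^s,\bar v^s\rangle}{T-s}
\le\sqrt{\frac{QV}{T(T-s)}} .
\]
We have $\Psi_0=0$ and $\sum_{s<T}(T-s)^{-1/2}\le2\sqrt T$. Summing over the stages gives
$Q\le4\sqrt{QV}+V$, and so $Q\le(2+\sqrt5)^2V\le18V$. Thus
$\mathbb E\,\kappa(\bigcup_sA_s)\le18V$, which completes the proof.
\end{proof}

\section{An improved EPTAS for MKP}

We now describe solutions of the reduced instance of Lemma~\ref{lem:reduce} by
columns. There are too many items and knapsacks to remember which ones have been used,
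so we organize them as follows.

The items of level $j$ are divided into $t/\mu=q^9$ \emph{lots}, each containing at
most $\mu$ items of every type. By (\ref{eq:J}) there are $O(d^{126/128})=O(d)$ lots in
total.

The knapsacks are ranked by non-increasing capacity. The first $d$ form \emph{tier}
$0$. For $j\ge1$, tier $j$ consists of the ranks in $(d(q/2)^K,\,dq^K]$. We cut it into at
most $dq$ \emph{groups} of $t$ consecutive knapsacks, the last possibly shorter. Note that
the index of a tier may exceed $J$.

Finally, we use a unit of volume $\rho$. It is guessed among $1$ and the numbers
$w/(2n)$, where $w$ is the weight of a small type.

\paragraph{Columns.}
Each column represents a \emph{move} of one of four kinds.
\begin{enumerate}
\item A \emph{knapsack move} names a knapsack and a content whose weight is within its
capacity. The content consists of
\begin{itemize}
\item a set of large items;
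\item for each medium type, at most $n$ bundles and at most $n$ \emph{slots}, a slot
having the weight of one item of the type;
\item for each small type, at most $n$ \emph{claims}, each with the weight and the
profit of one item of the type;
\item a \emph{reserve} of $k$ units of weight $\rho$, for an integer $0\le k\le2n^2$.
\end{itemize}
The move earns the profit of its large items and its claims.
\item A \emph{lot move} names a lot and marks each of its items as \emph{single},
\emph{bundled} or unused. It earns the profit of the single and the bundled items.
\item A \emph{small move} names a small type, of weight $w$. It either discards one
item of this type, or \emph{pours} one. Pouring earns the profit of the item and has
\emph{volume} $\lceil w/\rho\rceil$.
\item The \emph{empty move} does nothing.
\end{enumerate}
We let $T$ be $2n$ plus the number of lots.

\paragraph{Coordinates.}
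The following coordinates are exact.
\begin{enumerate}
\item[(E1)] The profit of the move, in units of $2^{-d}/d$. Here $U_r=d^22^d$.
\item[(E2)] For each large item, each lot and each knapsack of tier $0$, the indicator
that the move uses it. Here $U_r=1$.
\item[(E3)] The indicator of a positive reserve, with $U_r=n$; and the poured volume
minus the number of reserved units, with $U_r=4n^2$.
\item[(E4)] For each piece of each level $j$, the number of bundled items minus the
number of places in bundles; and the same difference for the sums of their indices. Here
$U_r=2h^3t$.
\end{enumerate}
Each small type, of profit $p$, has a flexible coordinate.
\begin{enumerate}
\item[(F)] The number of items of the type that the move claims, pours or discards. The
target is the number of items in the type. The tolerance is the least power of two that
is at least $d^{-5}/p$. Here $\kappa_r=2d$ and $U_r=n$.
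\end{enumerate}
The remaining coordinates count prefixes. We cut the types of level $j$, and the groups of
tier $j\ge1$, into \emph{blocks} of $h$ consecutive ones. The last block may be
incomplete. For a type or group $\tau$, let $\mathrm{pre}(\tau)$ be the part of its block up to
and including $\tau$.
\begin{enumerate}
\item[(P1)] For each medium type $\tau$, the number of single items minus the number of
slots with type in $\mathrm{pre}(\tau)$. The target is $0$.
\item[(P2)] For each group $\tau$, the indicator that the move names a knapsack in
$\mathrm{pre}(\tau)$. The target is the number of these knapsacks.
\end{enumerate}
In both cases $U_r=2ht$. The coordinate is exact if $\tau$ ends a complete block. Otherwise
it is flexible, with $\theta_r=t$ and $\kappa_r=2Kj$. There are $O(dq^2)$ prefix coordinates of
index $j$, and $O(dq^2/h)=O(d/q)$ of them are exact.

We call a sequence of moves \emph{admissible} if its sum satisfies the following
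conditions.
\begin{itemize}
\item The coordinates (E2) are at most $1$, and at most $d^{14}$ reserves are positive.
\item The volume coordinate in (E3) and all coordinates (E4) are zero.
\item The exact prefix coordinates equal their targets.
\item Every flexible coordinate is within $2\theta_r$ of its target.
\end{itemize}

\paragraph{The scheme.}
For every choice of the guesses we perform steps (S-1)--(S-4). At the end we perform
(S-5).
\begin{enumerate}
\item[(S-1)] Compute the reduced instance of Lemma~\ref{lem:reduce}.
\item[(S-2)] Compute the pieces, lots, tiers and blocks, and fix $\rho$.
\item[(S-3)] Fill the table of Section~\ref{sec:dp}, with the value $V=O(d)$ from
Lemma~\ref{lem:exist} below.
\item[(S-4)] Convert each admissible entry of stage $T$ into a packing by
Lemma~\ref{lem:convert} below, and add the items packed in (S-1).
\item[(S-5)] Return the most profitable packing found.
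\end{enumerate}

\subsection{Analysis of the Algorithm}\label{sec:analysis}

We show that a good regular sequence exists, that admissible sequences give packings,
and that the table can be filled quickly.

\begin{lemma}\label{lem:exist}
There is a value $V=O(d)$, depending only on $d$, with the following property. For the
correct guesses there is a regular and admissible sequence of $T$ moves with profit at
least $p(S)-1$, where $S$ is the solution from Lemma~\ref{lem:reduce}.
\end{lemma}

\begin{proof}
We make one move for every knapsack, with the large items that it holds in $S$. If it
holds $k$ items of a medium type, the move has $\lfloor k/\mu\rfloor$ bundles and $k\bmod\mu$
slots of that type. We mark as many of these items as there are slots as single, and the
others as bundled. Items outside $S$ are unused. These marks define one move for every
lot.

Call a knapsack \emph{rich} if its small items in $S$ have profit more than $d^{-13}$.
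At most $d^{14}$ knapsacks are rich. The other knapsacks claim their small items and have
no reserve.

If some knapsack is rich, let $w$ be the largest weight of a small item in a rich
knapsack, and take $\rho=w/(2n)$. We pour all small items of the rich knapsacks, except one
of weight $w$. This loses less than $1$. Let $R_b$ be the weight of the small items in the
rich knapsack $b$. The poured volume is at most $2n^2$, and it is also at most
\[
\Big(\sum_bR_b-w\Big)\Big/\rho+n=\sum_bR_b/\rho-n\le\sum_b\lfloor R_b/\rho\rfloor .
\]
So we can choose reserves $k_b\le\lfloor R_b/\rho\rfloor$ whose sum equals the poured volume.
Every small item that is neither claimed nor poured is discarded by a move of its own.
We pad the sequence to length $T$ with empty moves.

By construction the sequence is admissible, meets all targets exactly, and respects
the bounds $U_r$. It remains to bound $\sum_i\|y^i\|^2$.

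In a prefix coordinate of index $j$, each of our moves has an entry of absolute value
at most $h\mu$. Indeed, a knapsack has fewer than $\mu$ slots of each type, and a lot has
at most $\mu$ items of each type. The absolute values add up to at most $2ht$. Hence
\[
\theta_r^{-2}\sum_i(y^i_r)^2\le2h^2\mu/t=2q^{-3}.
\]
The flexible prefix coordinates thus contribute
$\sum_jO(dq^2)\cdot2Kj\cdot2q^{-3}=O(d)$.

For a coordinate $r$ in (F), let $p(r)$ be the profit of its type. Then
$\theta_r^{-2}\le d^{10}p(r)^2$. Each product $p(r)y^i_r$ lies between $0$ and $d^{-13}$, and
the sum of these products over all $r$ and $i$ is at most $2d^3$. So these coordinates
contribute at most $2d\cdot d^{10}\cdot d^{-13}\cdot2d^3=4d$.
\end{proof}

\begin{lemma}\label{lem:convert}
An admissible sequence of $T$ moves with profit $\Pi$ can be converted, with $2^{O(d)}$
operations, into a solution of the reduced instance with profit at least
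$(1-O(1/d))\Pi-O(1)$.
\end{lemma}

\begin{proof}
A knapsack may be named by several moves. We first give each knapsack move its own
\emph{copy} of the knapsack, and fill the copies. By (E2), no large item is used twice and
no medium item is marked twice.

\emph{Medium items.} Fix a level $j$. The types up to any given $\tau$ consist of complete
blocks and at most one partial block. By (P1), the numbers of single items and of slots
with these types differ by at most $2t$. Sort the single items and the slots by type.
If the $i$-th item has type $\tau$, then at most $i-1+2t$ slots have a smaller type. So the
item fits in slot $i+2t$, if that slot exists. At most $4t$ single items are left out.
By (E4) and Lemma~\ref{lem:bundle}, at most $12t$ bundled items are left out. Over all
levels the loss is $O(1)$.

\emph{Small items.} In each small type we cancel at most $2\theta_r$ claims or pourings, so
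that the others can be served by distinct items. This loses at most $4d^{-5}$ per type,
and at most $8$ in total. By (E3), the poured items weigh no more than the reserves. Lay
the positive reserves end to end on a line, and lay the poured items end to end from the
same starting point. An item that lies within one reserve is packed there. At most $d^{14}$
items cross a boundary between two reserves. We drop them and lose at most $1$.

\emph{Removing the copies.} A knapsack of tier $0$ has at most one copy, which we identify
with it. Consider a non-empty tier $j\ge1$, and number its knapsacks $1,2,\dots$ by rank.
For any $k$, apply (P2) at the end of the group containing knapsack $k$. It shows that the
first $k$ knapsacks have at most $k+3t$ copies. Sort the copies by the numbers of their
knapsacks. The $i$-th copy then belongs to a knapsack with number at least $i-3t$. For
$i>3t$ we put its content into knapsack $i-3t$, which is at least as large. We do this in
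all tiers.

In each tier $j\ge1$, at most $3t$ contents are still unplaced. Tier $j-1$ has at least
$d(q/2)^K/2\ge3t$ knapsacks, each large enough for any of these contents. Simultaneously for
all $j$, we empty the $3t$ least profitable knapsacks of tier $j-1$, and then put the
unplaced contents of tier $j$ there. The fraction of the profit that we lose is at most
\[
\sum_{j\ge1}\frac{3t}{d(q/2)^K/2}=\sum_{j\ge1}\frac{6\cdot2^K}{dq}=O(1/d).
\]
\end{proof}

\begin{lemma}\label{lem:time}
Step (S-3) takes $2^{O(d)}$ operations.
\end{lemma}

\begin{proof}
We first bound the number $Z$ in (\ref{eq:Z}). The coordinates (E1)--(E3) contribute a
factor $2^{O(d)}$: three of them have $U_r=2^{O(d)}$, and $O(d)$ of them have $U_r=1$. Every
other exact coordinate of index $j$ contributes a factor $2^{O(j)}$. By (\ref{eq:pieces})
and (\ref{eq:J}), the logarithm of the product of these factors is
\[
\sum_{j\le J}O(j)\,(dj/q+q^3\log d)+\sum_{j\ge1}O(j)\,d/q=O(d).
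\]
For the flexible coordinates we have
\[
\sum_{r\in\mathcal F}(2U_r+4\theta_r+1)2^{-\kappa_r}
\le\sum_{j\ge1}O(dq^2)\,O(ht)\,q^{-2K}+2d^5\cdot7\cdot2^d\cdot2^{-2d}=O(d).
\]
Together with $V=O(d)$, this gives $Z=2^{O(d)}$.

Now consider an extension problem. The new column is prescribed on
$\mathcal E\cup F'$, and each of its other coordinates is confined to an interval. The potential
is a sum of one term per coordinate. We try the empty move and the small moves one by
one.

For a knapsack move we try each knapsack, which determines (P2). The large items are
determined by (E2), and the reserve by (E3). We then scan the medium types, level by level
in order, and afterwards the small types. For each type we choose the numbers of slots and
bundles, or the number of claims. During the scan we remember five numbers: the profit so
far, the potential so far, the current coordinate (P1), and the two coordinates of the
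current piece. The condition on a coordinate is checked as soon as its value is final.
For each combination of the five numbers we keep a lightest partial content. At the end we
select a content of least potential among those that respect the capacity.

Each of the five numbers takes $2^{O(d)}$ values. For the potential this holds because the
tolerances are powers of two of size $2^{O(d)}$. Thus the potential is a multiple of
$(T\max_r\theta_r)^{-2}$, and it is at most $\kappa(\mathcal F)=2^{O(d)}$. For a lot move we try each lot
and perform the same scan item by item, with no capacity to check. So each of the $TZ^2$
extension problems takes $2^{O(d)}$ operations.
\end{proof}

We can now put the parts together. Every packing produced in (S-4) is feasible. For the
correct guesses, apply Lemma~\ref{lem:dp} to the sequence of Lemma~\ref{lem:exist}. The
table contains an entry that agrees with this sequence on all exact coordinates and is
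within $2\theta_r$ of each flexible target. That entry is admissible, and by (E1) its profit
is at least $p(S)-1$. Since $p(S)\le d$, Lemma~\ref{lem:convert} turns it into a solution of
profit $p(S)-O(1)$. By Lemma~\ref{lem:reduce}, the scheme returns a profit of at least
\[
OPT-C\ge(1-2C/d)\,OPT
\]
for an absolute constant $C$. We choose $d$ as the least power of two that is at least
$\max\{2C/\varepsilon,\;2^{K+3},\;\log n\}$.

There are $2^{O(d)}$ guesses. Each is processed with $2^{O(d)}$ arithmetic operations on
numbers whose length is polynomial in $|I|$ and $d$. The running time is therefore
$2^{O(1/\varepsilon)}|I|^{O(1)}$. The inequality $xy\le x^2+y^2$ turns this product into a sum, and
we obtain our main result.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, for every instance $I$ of the multiple
knapsack problem and every $\varepsilon\in(0,1)$, computes a feasible solution of profit at
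least $(1-\varepsilon)OPT$ in time $2^{O(1/\varepsilon)}+|I|^{O(1)}$.
\end{theorem}

Compared with \cite{J12}, the factor $\log^4(1/\varepsilon)$ has disappeared from the exponent.
By the reduction in the introduction, an exponent $o(1/\varepsilon)$ would solve Subset Sum in
subexponential time, even if it were achieved only for two equal knapsacks and unit
profits.

\subsection{Bin packing with one extra bin}

Consider $n$ items of size at most $1$, and $k$ bins of capacity $1$. If the total size
exceeds $k$, we report that $k$ bins do not suffice. Otherwise we set aside the items of
size at most $1/(k+1)$, as is usual for this problem \cite{JKMS}. At most $k(k+1)$ items
remain. We run our scheme on them with $k$ unit knapsacks, profits equal to sizes, and
$\varepsilon=1/(k+1)$. Here $d=O(k)$, so this takes $2^{O(k)}$ arithmetic operations.

If the items fit into $k$ bins, the scheme leaves out a total size of at most
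$\varepsilon k<1$. So if it leaves out more than $1$, we report that $k$ bins do not suffice.
Otherwise we put the items left out into one extra bin. We then add the items set aside,
moving on to the next bin whenever an item does not fit. If this failed, all $k+1$ bins
would have load greater than $k/(k+1)$, and the total size would exceed $k$. This proves the
following.

\begin{corollary}\label{cor:bin}
With $2^{O(k)}+O(n)$ arithmetic operations one can deterministically either pack $n$
given items into $k+1$ bins, or correctly report that they do not fit into $k$ bins.
\end{corollary}

\end{document}
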